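\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\frM}{\mathfrak M}
\newcommand{\frX}{\mathfrak X}
\newcommand{\bA}{\mathbf A}
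\newcommand{\bT}{\mathbf T}
\newcommand{\bG}{\mathbf G}
\newcommand{\Km}{\mathrm{K3}^{[m]}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lap}{Lap}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[From moduli of sheaves to Kulikov models]{From moduli of sheaves to Kulikov models of hyperk\"ahler varieties of $\Km$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every projective degeneration of hyperk\"ahler varieties of $\Km$-type, with $m-1$ squarefree, has a good model after base change and birational modification. The total space of this model is a complex manifold, its special fibre is a reduced simple normal crossings divisor, and the symplectic form extends to a nondegenerate logarithmic form. For arbitrary $m$ the same holds at every cusp of divisibility one. In types II and III the smooth fibres can be left unchanged, unless their Picard number is maximal.
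\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

By the theorem of Kulikov and Persson--Pinkham \cite{Kul,PP}, a projective degeneration of K3 surfaces becomes semistable with trivial canonical bundle after a base change and a modification of its special fibre. These models underlie the description of the boundary of the moduli space of K3 surfaces \cite{FS}. Their hyperk\"ahler analogues are the good degenerations of Nagai \cite{Nag}, which are semistable and carry a logarithmic symplectic form (see Definition \ref{def:good}).

In this paper, we prove an existence theorem of the same kind for varieties of $\Km$-type, $m\geq2$. The general fibre need not be a Hilbert scheme or a moduli space of sheaves, and the models have no stack structure.

Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV} settled type I, and studied minimal dlt models in types II and III. In these two types, good degenerations have been built from degenerations of surfaces. Nagai treated the Hilbert square in type II \cite{Nag}. Gulbrandsen, Halle, Hulek and Zhang treated Hilbert schemes of any length in type II \cite{GHH,GHHZ}. Shafi and Tschanz \cite{ST}, building on \cite{CT}, reached type III for the Hilbert schemes of two explicit degenerations of K3 surfaces. Generalised Kummer varieties are studied in \cite{HHZ,KH}. In general dimension, the good models in these works are Deligne--Mumford stacks, whose coarse spaces have quotient singularities. Moreover, their general fibres lie in Noether--Lefschetz divisors of the moduli space.

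\subsection{Results}

Let $Z\to\Delta$ be a flat projective morphism to a disc, whose fibres over $\Delta^*$ are hyperk\"ahler varieties of $\Km$-type. We shrink $\Delta$ whenever necessary.

\begin{maintheorem}\label{thm:A}
Suppose that $m-1$ is squarefree. After a finite base change, $Z$ is bimeromorphic over $\Delta$ to a good degeneration $Y\to\Delta$, with $Y$ a complex manifold. The fibres $Y_t$ for $t\neq0$ and the components of $Y_0$ are projective.
\end{maintheorem}

This covers $m=2,3,4$, and so all projective degenerations of Fano varieties of lines on cubic fourfolds, double EPW sextics, Debarre--Voisin fourfolds, EPW cubes and Lehn--Lehn--Sorger--van Straten eightfolds. The hypothesis on $m$ enters only through a condition on the monodromy, which we call divisibility one (Definition \ref{def:div}).

\begin{maintheorem}\label{thm:B}
Let $m\geq2$ be arbitrary, and let $Z$ be of type II or III and of divisibility one. Then the conclusion of Theorem \ref{thm:A} holds. If the Picard number of the very general fibre is less than its largest possible value, which is $19$ in type II and $20$ in type III, then $Y$ can be chosen isomorphic to $Z$ over $\Delta^*$.
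\end{maintheorem}

The Hilbert schemes of any projective type II or III degeneration of K3 surfaces have divisibility one. So, at the price of a base change, Theorem \ref{thm:B} removes from \cite[Theorem A]{ST} the stack structure, the choice of surface degeneration, and the need for the fibres to be Hilbert schemes.

The proof has three steps. First, we turn a moduli space of stable sheaves on a Kulikov model into a logarithmically smooth scheme, by flattening the pullback of the universal sheaf to root stacks. This is an analogue for surfaces of Gieseker's degeneration of moduli of bundles on curves \cite{Gie,Kau}. The ideals that we blow up are modelled on the constructions of Lafforgue and Faltings \cite{Laf,Fal01}, and moduli of sheaves on root stacks were studied by Talpo \cite{Tal}. Second, we use tropical curves to exclude strictly semistable limits. This gives a good degeneration for each torsion limit period. Third, we deform its special fibre and use the density of monodromy orbits to reach every limit period. Density arguments of this kind were used for smooth varieties by Markman--Mehrotra and Verbitsky \cite{MM,Ver15}.

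\subsection{Future directions}

We have neither proved nor disproved that the hypothesis of divisibility one can be dropped. The first remaining case is $m=5$, and the hypothesis is used only to apply Proposition \ref{prop:nobad}. We do not claim that $Y\to\Delta$ is projective, and we give no bound on the degree of the base change. It would be useful to have such a bound, and to identify the flops relating the models of Section \ref{sec:flat} to the stacks of \cite{ST}.

\subsection{Organisation}

Section \ref{sec:back} collects background on degenerations and periods. Section \ref{sec:flat} contains the flattening construction, and Section \ref{sec:trop} the tropical argument. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:global}.

\section{Background}\label{sec:back}

We work over $\CC$. This section fixes the notion of a good degeneration, states the Torelli theorem in the form we need, and introduces limit periods.

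\subsection{Good degenerations}

\begin{definition}\label{def:good}
A \emph{good degeneration} is a proper flat morphism $Y\to\Delta$, smooth over $\Delta^*$ with hyperk\"ahler fibres of dimension $2m$, such that
\begin{enumerate}
\item $Y$ is a complex manifold and $Y_0$ is a reduced simple normal crossings divisor;
\item there is a form $\sigma\in H^0(Y,\Omega^2_{Y/\Delta}(\log Y_0))$ with $\sigma^m$ nowhere zero.
\end{enumerate}
For $m=1$ this is a \emph{Kulikov model}. We also allow the base to be a neighbourhood $C$ of a point $0$ on a smooth algebraic curve, with local parameter $t$.
\end{definition}

\begin{remark}\label{rem:kkms}
Suppose that $Y$ is only logarithmically smooth over the base, for the divisorial structures given by $t=0$. By \cite{KKMS}, a finite base change and a projective toroidal modification make it semistable. Relative logarithmic differentials pull back under both operations, so (2) is preserved. In particular, good models persist under further base change.
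\end{remark}

A proper morphism to a disc is \emph{Moishezon} if it is bimeromorphic to a projective morphism. This holds if some line bundle on the total space is big on the general fibre. Recall also that, in a proper family, the locus over which a line bundle is ample is the complement of a closed analytic subset of the base.

\begin{lemma}\label{lem:moish}
Let $Y,Z\to\Delta$ be flat Moishezon morphisms, smooth with connected fibres over $\Delta^*$. If $Y_t$ and $Z_t$ are bimeromorphic for very general $t$, then $Y$ and $Z$ are bimeromorphic over $\Delta$ after a finite base change. If the very general fibres are isomorphic, the map can be chosen to be an isomorphism over $\Delta^*$.
\end{lemma}

\begin{proof}
The graphs lie in countably many components of the relative Douady space of $Y\times_\Delta Z$, each proper over $\Delta$ \cite{Fuj}. Being the graph of a bimeromorphic map, or of an isomorphism, is a constructible condition. So some irreducible closed subspace surjects onto $\Delta$ and generically parametrises such graphs. Take a general arc in it through a point over $0$.
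\end{proof}

\subsection{Varieties of $\Km$-type}\label{sec:hk}

Let $\widetilde\Lambda$ be the Mukai lattice, fix a primitive vector $v$ with $v^2=2m-2$, and put $\Lambda=v^\perp$. Fix an orientation of the positive $3$-spaces of $\Lambda_\RR$. A manifold of $\Km$-type has a canonical $O(\widetilde\Lambda)$-orbit of embeddings of its second cohomology in $\widetilde\Lambda$. The manifolds with an orientation-preserving marking by $\Lambda$ in this orbit form one connected component $\frM$ of the moduli space of marked manifolds \cite[Section 9]{Mar}. We use the following facts.
\begin{enumerate}
\item[(H1)] Two points of $\frM$ with the same period are bimeromorphic. They are isomorphic if they have a common K\"ahler class \cite{Ver13}, \cite[Theorem 1.3]{Mar}.
\item[(H2)] Orientation-preserving isometries of $\Lambda$ acting trivially on its discriminant group preserve $\frM$ \cite[Section 9]{Mar}.
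\item[(H3)] A hyperk\"ahler manifold having a line bundle of positive square is projective \cite{Huy}.
\item[(H4)] Let $u=(0,L,\chi)$ be a primitive Mukai vector on a projective K3 surface, with $L$ effective, $L^2=2m-2$ and $\chi\neq0$. For a generic polarisation, the moduli space of stable sheaves of class $u$ is a projective manifold of $\Km$-type. Mukai's Hodge isometry of its second cohomology with $u^\perp$ lies in the canonical orbit \cite{Yos}, \cite[Section 6]{BM}, \cite[Section 9]{Mar}.
\end{enumerate}

\subsection{Limit periods}\label{sec:limit}

Mark the fibres of $Z$ in $\frM$. After a base change, the monodromy on $H^2$ is $\exp N$ with $N$ nilpotent. Type I means $N=0$. Otherwise, as for K3 surfaces \cite{FS},
\[
Nx=(x,\delta)\lambda-(x,\lambda)\delta
\]
for independent $\delta,\lambda\in\Lambda_\QQ$ with $\delta^2=(\delta,\lambda)=0$. Here $\lambda^2=0$ in type II and $\lambda^2>0$ in type III. Put
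\[
J=\Lambda\cap\ker N\cap\im N,\qquad \overline\Lambda=(\Lambda\cap\ker N)/J .
\]
The lattice $J$ is isotropic. In type II it has rank $2$ and $\overline\Lambda$ has signature $(1,18)$. In type III it has rank $1$ and $\overline\Lambda$ has signature $(1,19)$. The N\'eron--Severi lattice of the very general fibre lies in $\ker N$ and embeds in $\overline\Lambda$.

\begin{definition}\label{def:div}
The degeneration has \emph{divisibility one} if $J\oplus\ZZ v$ is primitive in $\widetilde\Lambda$.
\end{definition}

For Hilbert schemes this holds because $J$ lies in $H^2$ of the surface, while $v$ lies in $H^0\oplus H^4$.

\begin{lemma}\label{lem:sqfree}
If $m-1$ is squarefree, every degeneration of type II or III has divisibility one.
\end{lemma}

\begin{proof}
The saturation of $J\oplus\ZZ v$ is generated by $J$ and a vector $(v+j)/d$ with $j\in J$ and $d\geq1$. Its square $(2m-2)/d^2$ is an even integer, so $d=1$.
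\end{proof}

Write $z=\log t/2\pi i$, and let $\check\Omega\subset\mathbb P(\Lambda_\CC)$ be the quadric of isotropic lines. If $\sigma_t$ is the period of $Z_t$, then $\omega_Z(t)=\exp(-zN)\sigma_t$ extends to a holomorphic map $\Delta\to\check\Omega$, by the nilpotent orbit theorem. Pairing with a generator of $\omega_Z(0)$ gives an embedding $\varpi\colon J\to\CC$ with discrete image. Thus $\bG=\CC/\varpi(J)$ is an elliptic curve or $\CC^*$.

Let $\bA$ be the affine space of complex linear forms on $\ker N$ which extend $\varpi$. It is the universal cover of the algebraic group
\[
\bT=\Hom(\overline\Lambda,\bG).
\]
The map $\omega\mapsto(\omega,\cdot)$ identifies $\bA$ with the set of isotropic vectors inducing $\varpi$ on $J$, modulo $\exp(\CC N)$. For each such vector, $\exp(zN)\omega$ lies in the period domain when $\operatorname{Im}z\gg0$.

\section{Flattening construction}\label{sec:flat}

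In this section $X\to C$ is a projective Kulikov model with a relative polarisation $H$, and $X_0=\sum_{i\in I}V_i$. We blow up a moduli space of sheaves on $X/C$, and compute the logarithmic tangent spaces of the result on root stacks of $X$.

\subsection{Statement and notation}

Let $M^*\to C\setminus0$ be a relative moduli space of stable sheaves with fixed Mukai vector. It is smooth, say of relative dimension $2m$, and carries Mukai's symplectic form \cite{Muk}. Let $M$ be its closure in Simpson's relative moduli space of semistable sheaves \cite{Sim}.

\begin{theorem}\label{thm:flat}
Suppose that every point of $M$ is a stable sheaf. Then there is a projective morphism of schemes $Y\to M$, an isomorphism over $M^*$, such that $Y\to C$ is logarithmically smooth and Mukai's form extends to a nondegenerate relative logarithmic form. Hence $M^*$ has a projective good model after a finite base change.
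\end{theorem}

For $d\in\ZZ^I$ put $F_d=\cO_X(-\sum d_iV_i)$. Given a total order on $I$, let $d^i\in\ZZ^I$ be the indicator vector of $\{j:j>i\}$. The associated \emph{alcove} is
\[
\alpha=\{a\in\RR^I: a_j-a_i\leq d^i_j\text{ for all }i,j\}.
\]
The translates of these finitely many alcoves by $\ZZ^I$ cover $\RR^I$.

Let $R=\CC[[s]]$ with $s^e=t$. For $a\in(\frac1e\ZZ)^I$, let $F_a$ be the divisorial sheaf $\cO(-\sum ea_iV_i)$ on $X_R$. Near a point of $X_0$, write $t=\prod_{j\in I'}x_j$, where $V_j=\{x_j=0\}$ are the components through the point. Then $F_a$ is pulled back from the toric local model, where it is the free $R$-module on the monomials
\begin{equation}\label{eq:mon}
t^{\max_j(a_j-\nu_j)}x^\nu,\qquad \nu\in\ZZ^{I'}/\ZZ(1,\dots,1).
\end{equation}
For fixed $\nu$, a single index $j$ attains the maximum on all of $\alpha$, and the monomial then lies in $t^{a_j}F_{d^j}$. Therefore
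\begin{equation}\label{eq:gen}
F_a=\sum_{i\in I}t^{a_i}F_{d^i}\qquad(a\in\alpha).
\end{equation}

\subsection{The blow-up}

\'Etale locally on $M$ there is a universal sheaf $E$, unique up to a line bundle. Fix $k\gg0$ and let $W_d$ be the pushforward of $E\otimes F_d\otimes H^k$ to $M$. For the finitely many $d=d^i$, these are vector bundles of one rank $r$. They are subsheaves of $W_0$, equal to it over $M^*$. We take $k$ so large that, for each alcove, the Quot scheme of quotients of $\bigoplus_iE\otimes F_{d^i}$ with the Hilbert polynomial of $E$ embeds in the Grassmannian of rank $r$ quotients of $\bigoplus_iW_{d^i}$.

For $n\in\ZZ_{\geq0}^I$ with $\sum n_i=r$, define an ideal $\cI_{\alpha,n}\subset\cO_M$ by
\[
\im\Big(\bigotimes_i\textstyle\bigwedge^{n_i}W_{d^i}\to\det W_0\Big)=\cI_{\alpha,n}\cdot\det W_0 .
\]
It is independent of the choice of $E$ and trivial on $M^*$. It is trivial everywhere when $n$ is concentrated at the largest element of $I$.

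On the normalised blow-up of all these ideals, they define Cartier divisors $f_\alpha(n)$. Let $\tau$ be the divisor of $t$. Call a divisor \emph{small} if it is an integer combination of $\tau$ and the $f_\alpha(n)$ whose coefficients have absolute values summing to at most $10r|I|$. Let $Y$ be the further normalised blow-up of the fractional ideals $\cO+\cO(-p)$, for all small $p$. Locally on $Y$, every small divisor is effective or has effective negative.

Fix a closed point $y\in Y_0$ and an arc $\Spec R\to Y$ through $y$ with $t=s^e$. Let $\cP$ be the free abelian group of germs of divisors at $y$ generated by $\tau$ and the $f_\alpha(n)$. The order along the arc gives $\rho\colon\cP\to\frac1e\ZZ$ with $\rho(\tau)=1$. A small $p$ is effective exactly when $\rho(p)\geq0$, and zero exactly when $\rho(p)=0$.

For $a\in\RR^I$, call $n$ a \emph{minimiser at $a$} if it minimises $\rho f_\alpha(n)+\langle n,a\rangle$. The minimum is the valuation of the determinant of the lattice $\sum t^{a_i}W_{d^i}$ along the arc, after a suitable extension of valuation rings. Divide $\alpha/\RR(1,\dots,1)$ into open \emph{cells}, according to the open face of $\alpha$ and the set of minimisers. Call $n,n'$ \emph{adjacent} if $n-n'$ is a difference of two standard basis vectors.

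\begin{lemma}\label{lem:cells}
Each closed cell is defined by inequalities $a_j-a_i\leq\rho(p)$, where $p$ is $0$, $\pm\tau$ or a difference of two values of $f_\alpha$. Any two adjacent $n,n'$ are both minimisers at some vertex.
\end{lemma}

\begin{proof}
The valuations of the maximal minors of a matrix form a valuated matroid \cite{DW}. The function $\rho f_\alpha$ is obtained from one by aggregating columns, so it is M-convex \cite[Chapter 6]{Mur}. We use two properties of M-convex functions proved there. First, $n$ is a minimiser as soon as no adjacent vector gives a smaller value. This proves the first claim. Second, such functions are integrally convex, so their convex extension is linear on the segment $[n,n']$. A supporting hyperplane at the midpoint gives $a\in\RR^I$ at which both are minimisers.

Put $a'_j=\min_i(a_i+d^i_j)$. Then $a'\in\alpha$ and $a'\leq a$. Since $d^i_l\leq d^i_j+d^j_l$, we have $\sum t^{a'_i}W_{d^i}=\sum t^{a_i}W_{d^i}$. So the minimum is unchanged, and $n,n'$ are minimisers at $a'$. They remain so at the vertices of its cell.
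\end{proof}

Normalise one fixed coordinate to be $0$. Each vertex is determined by equalities $a_j-a_i=\rho(p)$ along a spanning tree on $I$, and so lifts to $\cP^I$. Let $A\subset\cP^I$ be the finite set of these lifts, for all alcoves. It contains $0$. For $a,b\in A$ and $|l|\leq2$, the divisors
\[
f_\alpha(n)-f_\alpha(n')+\langle n-n',a\rangle\qquad\text{and}\qquad (a-b)_i-(a-b)_j-l\tau
\]
are small, so their signs can be read from $\rho$.

\subsection{Sheaves on the root stack}

Let $\pi\colon\frX\to X_R$ be the stack obtained by adjoining $e$-th roots of the $x_j$ with product $s$. It is regular, and $\pi$ is an isomorphism in codimension one. It has line bundles $\cL_a$, for $a\in(\frac1e\ZZ)^I$, with $\pi_*\cL_a=F_a$. Let $E_R$ be the sheaf given by the arc, and let $\cE$ be $\pi^*E_R$ modulo its $s$-torsion. As $\pi_*$ is exact,
\[
E_a:=\pi_*(\cE\otimes\cL_a)=F_aE_R\subset E_R[1/t].
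\]

\begin{lemma}\label{lem:res}
Locally on $X_R$, the sheaf $\cE$ has a finite resolution by direct sums of the line bundles $\cL_{-\rho(a)}$, $a\in A$.
\end{lemma}

\begin{proof}
Work at a closed point, lying on the components indexed by $I'$. There $\frX$ is the quotient of a regular local scheme by a finite abelian group. Its characters are given by the $\cL_a$, and depend exactly on the differences $a_j-a_{j'}$ modulo $\ZZ$, for $j,j'\in I'$. Let $K(a)$ be the pushforward of the Koszul complex of the $x_j^{1/e}$ on $\cE\otimes\cL_a$. By Nakayama's lemma, $\cL_{-a}$ occurs in the minimal resolution of $\cE$ if and only if $K(a)$ is not exact. We may assume $a\in\alpha$.

The terms of $K(a)$ are the sheaves $E_{a+\mathbf 1_S/e}$ for $S\subset I'$. Divide each by $sE_a$, which changes $K(a)$ by an acyclic complex. The term for $S$ becomes the image in $E_a/sE_a$ of $E_R$ times those monomials \eqref{eq:mon} whose maximum is not attained in $S$. This set of monomials, and their expression through \eqref{eq:gen} modulo $s$, depend only on the open face of $\alpha$ containing $a$.

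Next, $E_a/sE_a$ is a quotient of $\bigoplus_i(E_R/sE_R)\otimes F_{d^i}$. Its Pl\"ucker coordinates of type $n$ vanish unless $n$ is a minimiser. For a minimiser they are the reductions of $t^{-\rho f_\alpha(n)}$ times the minors of type $n$. So this quotient depends only on the set of minimisers. It follows that the exactness of $K(a)$ depends only on the cell of $a$, and not on $e$.

Suppose $K(a)$ is not exact. Replacing $e$ by a multiple replaces $\cE$ by its flat pullback, whose minimal resolution involves only characters with all differences $a_j-a_{j'}$ in $\frac1e\ZZ$. Hence these differences lie in $\frac1e\ZZ$ at every rational point of the cell, so they are constant on it. A vertex of the cell therefore gives the same character as $a$.
\end{proof}

Form the matrix algebra $\cA_R=\bigoplus_{a,b\in A}F_{\rho(a-b)}$ and its module $\mathbf E_R=\bigoplus_{a\in A}E_{\rho(a)}$. Both are flat over $R$. A subscript $0$ denotes their reductions modulo $s$.

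\begin{lemma}\label{lem:ext}
The $R$-module $\Ext^1_{\cA_R}(\mathbf E_R,\mathbf E_R)$ is free of rank $2m$, and Mukai's pairing on it is perfect. Its reduction modulo $s$ is $\Ext^1_{\cA_0}(\mathbf E_0,\mathbf E_0)$.
\end{lemma}

\begin{proof}
The exact functor $\bigoplus_a\pi_*(\,\cdot\otimes\cL_{\rho(a)})$ takes each $\cL_{-\rho(b)}$ to a summand of $\cA_R$, and preserves homomorphisms out of it. By Lemma \ref{lem:res},
\[
K:=\RHom_{\frX}(\cE,\cE)=\RHom_{\cA_R}(\mathbf E_R,\mathbf E_R).
\]
This is a perfect complex of $R$-modules, and $K\otimes^{\mathbf L}\CC=\RHom_{\cA_0}(\mathbf E_0,\mathbf E_0)$ by flatness.

The pushforward of a vector bundle on $\frX$ is maximal Cohen--Macaulay, and its dual is the pushforward of the dual bundle. So $\pi_*$ commutes with derived duals of perfect complexes. Since $X_R/R$ is Gorenstein with trivial dualising sheaf, the trace pairing gives $K\cong K^\vee[-2]$.

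The complex $K\otimes^{\mathbf L}\CC$ has no negative cohomology. Its $H^0$ is $\CC$, because $\mathbf E_0$ is generated by its summand for $a=0$, which is a stable sheaf. By duality and the constancy of the Euler characteristic, its cohomology has dimensions $1,2m,1$ in degrees $0,1,2$ and vanishes otherwise. These are also the generic dimensions, so the cohomology of $K$ is free and commutes with reduction.
\end{proof}

\subsection{Logarithmic smoothness}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Choose a finitely generated saturated monoid $P\subset\cP$ of effective divisors which contains the small effective ones and has $\tau$ in its interior. Put $U=\Spec\CC[P]\times_{\mathbb A^1}C$, where $t=\chi^\tau$, and let $u_0\in U$ be the torus-fixed point. \'Etale locally at $y$, choose equations $g_p$ for $p\in\cP$, multiplicative in $p$ and with $g_\tau=t$. Let $T$ be the identity component of $\Hom(\cP/\ZZ\tau,\mathbb G_m)$, and consider
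\[
Y\times T\to U,\qquad \chi^p\mapsto\theta(p)g_p\quad(\theta\in T).
\]
We show that this map is smooth at $(y,1)$.

For each alcove and each of its lifted vertices $a$, the functions $\chi^{a_i}$ define a quotient $\bigoplus_iE\otimes F_{d^i}\to E$ over $M^*\times_CU$. Let $Q$ be the closure of $M^*\times_CU$ in the product of the corresponding Quot schemes over $M\times_CU$. The Pl\"ucker coordinates generate the fractional ideals $\sum_n\chi^{\langle n,a\rangle}\cI_{\alpha,n}$. These become invertible on $Y\times T$, where their summands are totally ordered. So $Y\times T$ maps to $Q$ near $(y,1)$. Let $q$ be the image of this point.

\emph{Step 1: $Q\to U$ is smooth at $q$.} Let $c=a-b$ with $a,b\in A$. The elements $c_j-\nu_j\tau$ are totally ordered by $P$. So the monomials $\chi^{\max_j(c_j-\nu_j\tau)}x^\nu$ define a sheaf $F_c$ on $X\times_CU$, flat over $U$. These sheaves satisfy the analogue of \eqref{eq:gen} and form an algebra $\cA=\bigoplus F_{a-b}$. The universal quotients on $X\times_CQ$ have no $t$-torsion, so they are the sheaves $F_aE$. Their sum over $A$ is an $\cA$-module, flat over $Q$. Along the arc we recover $\cA_R$ and $\mathbf E_R$.

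A tangent vector at $q$ to the fibre of $Q$ over $u_0$ thus gives a class in $\Ext^1_{\cA_0}(\mathbf E_0,\mathbf E_0)$. The module determines $E$, as the summand for $a=0$, and the quotients, as the multiplication maps from that summand. So this map on tangent vectors is injective, and the tangent space has dimension at most $2m$ by Lemma \ref{lem:ext}. Hence $\widehat\cO_{Q,q}$ is a quotient of the domain $\widehat\cO_{U,u_0}[[z_1,\dots,z_{2m}]]$. The two rings have the same dimension, so they are equal.

\emph{Step 2: $Y\times T\to Q$ is an isomorphism near $(y,1)$.} A Pl\"ucker coordinate of type $n$ is nonzero at $q$ whenever $n$ is a minimiser. If $n,n'$ are both minimisers at $\rho(a)$, then near $q$
\[
\chi^{\langle n,a\rangle}\cI_{\alpha,n}\cO_Q=\chi^{\langle n',a\rangle}\cI_{\alpha,n'}\cO_Q,
\]
while $\langle n-n',a\rangle=f_\alpha(n')-f_\alpha(n)$ in $\cP$. By Lemma \ref{lem:cells}, this applies to every adjacent pair. Starting from the $n$ whose ideal is trivial, we find $\cI_{\alpha,n}\cO_Q=(\chi^{f_\alpha(n)})$ for all $n$.

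So all the ideals blown up in the definition of $Y$ are invertible near $q$. By Step 1, $Q$ is normal there, and hence maps to $Y$. The ratios $\chi^p/g_p$ are units for $p=\tau$ and $p=f_\alpha(n)$, hence for all $p$. They define a map to $T$. The resulting map $Q\to Y\times T$ is the required inverse.

\emph{Step 3: the symplectic form.} We have shown that $Y\times T\to U$ is smooth, and $Y_0\times T$ is the preimage of the toric boundary. Thus $Y\to C$ is logarithmically smooth at $y$, and its logarithmic tangent bundle pulls back to $T_{Q/U}$. Along the arc, the Kodaira--Spencer map from $T_{Q/U}$ to $\Ext^1_{\cA_R}(\mathbf E_R,\mathbf E_R)$ is a map of free modules of rank $2m$, injective modulo $s$. It is therefore an isomorphism. By Lemma \ref{lem:ext}, Mukai's form is regular and nondegenerate along the arc, as a logarithmic form. The arc was arbitrary and $Y$ is normal, so the same holds on $Y$. The last assertion follows from Remark \ref{rem:kkms}.
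\end{proof}

\section{Tropical curves and stability}\label{sec:trop}

We now verify the hypothesis of Theorem \ref{thm:flat} for one-dimensional sheaves. The difficulty is that, in type III, a primitive curve class can become numerically divisible on the special fibre, and a generic polarisation alone does not then exclude strictly semistable sheaves.

\subsection{Limit cycles}

Let $X\to C$ be a projective Kulikov model of type II or III. Define $N$ and $J\subset H^2(X_t,\ZZ)$ as in Section \ref{sec:limit}. Let $L$ be a line bundle on $X$, effective and of positive square on the general fibre. We assume:
\begin{enumerate}
\item[(i)] $\ker N$ is spanned over $\QQ$ by $J$ and the classes of line bundles on $X$;
\item[(ii)] $J\oplus\ZZ L$ is primitive in $H^2(X_t,\ZZ)$.
\end{enumerate}
A \emph{limit cycle} is the specialisation to $X_0$ of a curve in $|L|$ defined over a finite extension of $\CC((t))$. An effective subcycle $B$ of a limit cycle is \emph{bad} if, for some $0<\kappa<1$,
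\[
B\cdot y=\kappa\,(L,y)\qquad\text{for all }y\in\Pic X .
\]
The pairing on the right is taken on $X_t$.

\begin{proposition}\label{prop:nobad}
After a finite base change and a projective toroidal modification, $X$ is a Kulikov model without bad cycles.
\end{proposition}

\begin{corollary}\label{cor:stable}
On this model, let $\chi\neq0$ and let $H$ be generic. Then the moduli space of sheaves with Mukai vector $(0,L,\chi)$ satisfies the hypothesis of Theorem \ref{thm:flat}.
\end{corollary}

\begin{proof}
The support cycle of a sheaf in $M_0$ is a limit cycle. If the sheaf is strictly semistable, some proper nonzero subcycle $B$ satisfies $\chi\,(B\cdot H)=\chi'(L,H)$ with $\chi'\in\ZZ$. There are finitely many numerical classes of subcycles, and none is bad. So these equations define a locally finite set of proper hyperplanes in the ample cone.
\end{proof}

\begin{lemma}\label{lem:noclass}
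If $B$ is bad, there is no $w\in H^2(X_0,\ZZ)$ with $B\cdot y=(w,y)$ for all $y\in\Pic X$.
\end{lemma}

\begin{proof}
By (i), the class $w-\kappa L$ on $X_t$ would lie in the radical $J_\QQ$ of $\ker N$. By (ii), $\kappa$ would be an integer.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nobad} in type II]
Work over a disc. The map $H^2(X_0,\ZZ)\to J^\perp$ has finite cokernel, by the local invariant cycle theorem. By the Wang sequence and the sequence of the pair $(X,X\setminus X_0)$, the cokernel embeds in $H_3(X_0,\ZZ)$. This group is torsion-free, because $H^4(X_0,\ZZ)=\bigoplus H^4(V_i,\ZZ)$ is. So the map is surjective.

A bad cycle gives an integral linear form on $H^2(X_0,\ZZ)$. It vanishes on the classes of the $V_i$, which span the kernel over $\QQ$. It also vanishes on the weight one part, which maps onto $J_\QQ$. So it is a form on the unimodular lattice $J^\perp/J$, contradicting Lemma \ref{lem:noclass}.
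\end{proof}

\subsection{A limiting tropical curve}

Now let $X$ be of type III. Its dual complex $\Pi$ is a triangulated sphere, which we may assume simplicial after subdividing. It has an integral affine structure away from its vertices. All piecewise linear (PL) and affine functions below are rational.

By \cite{KKMS}, there is a tower $X\leftarrow X_1\leftarrow X_2\leftarrow\cdots$ of projective Kulikov models, given by base changes and subdivisions of $\Pi$, such that every PL function $\varphi$ defines a vertical $\QQ$-divisor $D_\varphi$ on $X_j$ for large $j$. We may arrange that $D_\varphi$ is eventually integral if $\varphi$ has integral slopes. The barycentric coordinate $\varphi_i$ gives the pullback of $V_i$. The components created by subdivision are toric, and $D_\varphi$ is nef on those near whose vertex $\varphi$ is convex.

Suppose, for a contradiction, that every $X_j$ has a bad cycle $B_j$, contained in the limit of a curve $C_j$. We pass to subsequences freely. Since $\kappa(L,H)\in\ZZ$, we may assume $\kappa$ is constant. List the components $G$ of $B_j$, repeated according to multiplicity. For each, choose a point of $C_j$ specialising to a general point of $G$, and let $\xi_G\in\Pi$ be its tropicalisation. For a line bundle $y$ on a model in the tower, consider for large $j$ the measure
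\[
\sum_G(G\cdot y)\,\delta_{\xi_G}.
\]
It has total mass $\kappa(L,y)$, and its weights are nonnegative integers if $y$ is ample on its model. By a diagonal argument, we may assume that for every $y$ these measures converge. The limit $\mu(y)$ has finite support and integer weights. Write $\mu(\varphi)=\mu(D_\varphi)$. Then:
\begin{enumerate}
\item[(a)] $\mu(\varphi)$ is linear in $\varphi$, depends locally on $\varphi$, and has total mass zero;
\item[(b)] away from the vertices of $\Pi$, it is nonnegative where $\varphi$ is convex, and so vanishes where $\varphi$ is affine.
\end{enumerate}

\begin{lemma}
All the measures $\mu(y)$ are supported on one finite union of segments $\Theta\subset\Pi$.
\end{lemma}

\begin{proof}
At a triple point, expand a section $f$ of $L$ as $\sum c_\nu(f)x^\nu$. The sum runs over the monomials not divisible by $t=x_1x_2x_3$, and the $c_\nu$ lie in the dual of the finite $\CC[[t]]$-module $H^0(L)$. The elements $c_\nu\otimes x^\nu$ generate a graded module over $\CC[[t]][x_1,x_2,x_3]/(x_1x_2x_3-t)$. Finitely many of them suffice, as this ring is Noetherian.

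Hence, for any $f$ over any finite extension, and at any point tropicalising into the open triangle, the terms of least valuation are among these finitely many. At a zero of $f$, two of them have equal valuation. So the tropicalisation of $C_j$ lies in the $1$-skeleton of $\Pi$ together with a bounded number of lines in each triangle. Pass to a subsequence along which the lines converge.
\end{proof}

We regard $\Theta$ as a graph containing the vertices and the $1$-skeleton of $\Pi$.

\begin{lemma}\label{lem:lap}
Each oriented edge $\gamma$ of $\Theta$ has an integral vector $u_\gamma$, a nonnegative multiple of its direction, with $u_{-\gamma}=-u_\gamma$, such that for all PL functions $\varphi$
\[
\mu(\varphi)=\Lap\varphi:=\sum_{\xi\in\Theta}\ \sum_{\gamma\text{ leaving }\xi}d\varphi_\xi(u_\gamma)\,\delta_\xi .
\]
Here the derivatives are one-sided, and both directions are counted at interior points of edges.
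\end{lemma}

\begin{proof}
Let $\ell$ be affine near the open edge $\gamma$. Choose a PL function $\varphi$ near $\gamma$ which is $0$ near an initial segment and $\ell$ near a final segment, and put $\Phi(\ell)=\mu(\varphi)(\gamma)$. By (a) and (b), this is independent of $\varphi$ and linear in $\ell$. It is an integer if $\ell$ has integral slope. In particular it is an integer on every rational constant, so it vanishes on constants. Thus $\Phi(\ell)=d\ell(u_\gamma)$ for an integral vector $u_\gamma$.

If $\ell$ increases along $\gamma$, we may compute $\Phi(\ell)$ with the convex function $\max(0,\ell-c)$ for a suitable constant $c$. So $d\ell(u_\gamma)\geq0$ for all such $\ell$, and $u_\gamma$ is a nonnegative multiple of the direction of $\gamma$.

Let $\varphi$ be convex near $\xi\in\gamma$. Choose affine functions $\ell_-,\ell_+$ which are smaller than $\varphi$ at $\xi$, and exceed it on $\gamma$ shortly before and shortly after $\xi$ respectively. Their slopes along $\gamma$ can be taken arbitrarily close to the one-sided slopes of $\varphi$. Put $\varphi'=\max(\varphi,\ell_-,\ell_+)$. On a short segment around $\xi$, the nonnegative measures $\mu(\varphi')$ and $\Lap\varphi'$ both have mass $\Phi(\ell_+-\ell_-)$. Letting the slopes converge gives $\mu(\varphi)(\xi)\leq(\Lap\varphi)(\xi)$.

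This inequality applies equally to $\varphi'$ at each point of the segment. As the total masses agree, it is an equality at $\xi$, near which $\varphi'=\varphi$. Every PL function is locally a difference of convex ones, so the formula holds on open edges. At a vertex, cut $\varphi$ off outside a small neighbourhood and use that both sides have total mass zero.
\end{proof}

\subsection{From the tropical curve to an integral class}

\begin{proof}[Proof of Proposition \ref{prop:nobad} in type III]
Only boundedly many $G$ have nonzero pushforward $\overline G$ in $X_0$, and these have bounded degree. We may assume that their number and classes are independent of $j$, and that their points converge. From now on $\xi_G$ denotes the limit. If $\varphi_i(\xi_G)>0$, then $\overline G$ lies in $V_i$. So we can define
\[
w_i=\sum_G\varphi_i(\xi_G)[\overline G]\in H^2(V_i,\RR).
\]
Then $\sum_iw_i\cdot y=\kappa(L,y)$ for $y\in\Pic X$. On the double curve $D_{ik}=V_i\cap V_k$, Lemma \ref{lem:lap} gives
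\[
w_i\cdot D_{ik}=\int\varphi_i\,d\mu(\varphi_k)=\int\varphi_i\,\Lap\varphi_k .
\]
This is symmetric in $i$ and $k$, by integration by parts on $\Theta$. So the $w_i$ glue to a class $w\in H^2(X_0,\RR)$. We shall make it integral by subtracting vertical classes.

For $\xi$ in the open edge $ik$, write $\sum_{\xi_G=\xi}\overline G=m_\xi D_{ik}$, and put $\beta_{ik}=\sum_\xi m_\xi\varphi_i(\xi)$. Then $\beta_{ik}+\beta_{ki}\in\ZZ$, and
\[
w_i\equiv\sum_k\beta_{ik}D_{ik}\pmod{H^2(V_i,\ZZ)}.
\]

Fix a triangle $ikl$. The quantity $(\varphi_i\,d\varphi_k-\varphi_k\,d\varphi_i)(u_\gamma)$ is constant along each edge $\gamma$ of $\Theta$ in its interior. At interior vertices the outgoing $u_\gamma$ sum to zero, by (b). So the sum of this quantity over the edges entering the interior from the boundary is zero.

The corners of the triangle contribute integers. At a point $\xi$ of the open side $ik$, each entering edge contributes $-\varphi_i(\xi)\,d\varphi_l(u_\gamma)$ modulo $\ZZ$. Since $\varphi_l$ vanishes on the other triangle containing $ik$,
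\[
\sum_\gamma d\varphi_l(u_\gamma)=\mu(\varphi_l)(\xi)=m_\xi\,D_{ik}\cdot V_l=m_\xi .
\]
So this side contributes $-\beta_{ik}$ modulo $\ZZ$. A cyclic permutation of $i,k,l$ changes the form $\varphi_i\,d\varphi_k-\varphi_k\,d\varphi_i$ by a constant integral form. Hence $\beta_{ik}+\beta_{kl}+\beta_{li}\in\ZZ$.

As $H^1(\Pi,\RR/\ZZ)=0$, there are real numbers $b_i$ with $\beta_{ik}\equiv b_k-b_i$. The class $\sum b_k[V_k]$ restricts to $\sum_k(b_k-b_i)D_{ik}$ on $V_i$, and to zero on $X_t$. So $w-\sum b_k[V_k]$ is integral on every component. The double curves are rational, so by Mayer--Vietoris it comes from $H^2(X_0,\ZZ)$. This contradicts Lemma \ref{lem:noclass} for the bad cycle $\sum\overline G$.
\end{proof}

\section{Global construction}\label{sec:global}

Let $Z\to\Delta$ be of type II or III and of divisibility one, with the notation of Section \ref{sec:limit}. We construct a good degeneration with the same monodromy, and then deform it until it has the periods of $Z$.

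\subsection{A reference degeneration}

Fix an isotropic vector $\omega_0$ which induces $\varpi$ on $J$ and whose image in $\bT$ is torsion. The lattice $\Lambda_0=\Lambda\cap\ker N\cap\omega_0^\perp$ maps isomorphically onto a sublattice of finite index in $\overline\Lambda$. Its orthogonal complement $\Lambda_{\mathrm{tr}}\subset\Lambda$ has signature $(2,2)$ or $(2,1)$. Its complex span contains $\omega_0$ and $\im N$, and $\Lambda_{\mathrm{tr}}\cap\ker N=J$.

\begin{proposition}\label{prop:ref}
After replacing $N$ by a positive multiple, there is a projective good degeneration $Y^0\to\Delta$ whose smooth fibres are marked in $\frM$ and have periods $\exp(zN)\omega_0$.
\end{proposition}

\begin{proof}
The complement of $\Lambda_0$ in $\widetilde\Lambda$ has rank at most $5$, so the discriminant group of $\Lambda_0$ has at most $5$ generators. By \cite[Corollary 1.13.5]{Nik}, $\Lambda_0$ contains a unimodular hyperbolic plane. The complement of this plane in $\widetilde\Lambda$ is a K3 lattice containing $\Lambda_{\mathrm{tr}}$ and $v$.

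The period domain of $\Lambda_{\mathrm{tr}}$ is a half-plane or a product of two, and $\exp(zN)\omega_0$ describes the germ of a modular curve at a cusp. After base change, it is therefore the period map of an algebraic family of projective K3 surfaces, on which every class orthogonal to $\Lambda_{\mathrm{tr}}$ comes from a line bundle. One of $\pm v$ is the class of an effective line bundle $L$.

We claim that this family has a projective Kulikov model. Semistable reduction and the minimal model program \cite[Chapter 7]{KM} give a projective, $\QQ$-factorial, terminal model $X$ with $K_X\sim0$ and $(X,X_0)$ dlt. It is factorial by \cite[Lemma 5.1]{Kaw}. So line bundles extend to $X$, and the components of $X_0$ are Cartier. Hence $X_0$ has simple normal crossings, except for Du Val points away from the double curves.

The vanishing cycles of such a point span a negative definite lattice, on which the unipotent monodromy acts trivially. They are orthogonal to every line bundle on $X$. So they lie in $\Lambda_{\mathrm{tr}}\cap\ker N=J$, which is isotropic. Thus there are no such points, proving the claim.

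Assumption (i) of Section \ref{sec:trop} holds by construction, and (ii) is divisibility one. Choose a line bundle $D$ with $\chi=(L,D)\neq0$. Corollary \ref{cor:stable} and Theorem \ref{thm:flat} give a projective good model for the moduli space of sheaves with Mukai vector $(0,L,\chi)=\exp(D)(0,L,0)$. The isometry $\exp(D)$ fixes $\Lambda_{\mathrm{tr}}$. So (H4) gives a marking with the required periods, which lies in $\frM$ after possibly changing its sign.
\end{proof}

Choose relatively ample classes on $Y^0$ which restrict to a basis of $\Lambda_0\otimes\QQ$. Let $\cC$ be the cone of positive rational combinations of this basis. Each $x\in\cC$ thus has an ample lift $\tilde x\in H^2(Y^0_0,\QQ)$.

Call a rational class in $\ker N$ \emph{positive} if it has positive square and lies in the same half of the positive cone of $\overline\Lambda_\RR$ as $\cC$. This half is determined by the orientation of $\Lambda$. So the polarisation of $Z$ is positive.

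\subsection{Deforming the special fibre}

A \emph{log fibre} will mean a proper simple normal crossings scheme $D$ with projective components and a logarithmic structure of semistable type. We require a nondegenerate logarithmic $2$-form, and the logarithmic Hodge numbers of $\Km$-type. Concretely, the logarithmic structure consists of a line bundle with section $(L_i,s_i)$ for each component, and a trivialisation of $\bigotimes L_i$, locally as on the special fibre of a semistable family. We do not require $D$ to be projective.

We only consider log fibres joined to $Y^0_0$ by a path of log fibres. The path transports the topological data of $Y^0$: the marking, the Fujiki relation, the monodromy, and the surjection $H^2(D,\QQ)\to\ker N$.

\begin{lemma}\label{lem:kur}
A log fibre has a universal deformation over a polydisc $\cK$ with a coordinate $t$, locally of the form $x_1\cdots x_k=t$. It carries a nondegenerate relative logarithmic form $\sigma$. If $\omega=\exp(-zN)[\sigma]$, then
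\[
(\omega,t)\colon\cK\to\check\Omega\times\CC
\]
is an open embedding. For positive $x$, a multiple of any lift of $x$ to $H^2(D,\QQ)$ is the class of a line bundle over the hypersurface $\cK_x=\{(\omega,x)=0\}$.
\end{lemma}

\begin{proof}
A logarithmic deformation is a flat deformation of $D$, of the $(L_i,s_i)$ and of the trivialisation, under which $\prod s_i=t$. These data have an analytic Kuranishi space, obtained from that of $D$ by the representability of line bundles and their sections. Logarithmic deformations of a proper, saturated, logarithmically smooth scheme with trivial logarithmic canonical bundle are unobstructed \cite{FP}. So this space is smooth over the $t$-line, of relative dimension $h^1(T_{\log})=21$. It is universal because $H^0(T_{\log})\cong H^0(\Omega^1_{\log})=0$.

The logarithmic Hodge--de Rham spectral sequence of $D$ degenerates \cite{FFR}. By semicontinuity, the Hodge sheaves of the family are then locally free, and the form extends. The Fujiki relation gives $\omega^2=0$. Along $t=0$, the derivative of $\omega$ is contraction with $\sigma$, which is an isomorphism $H^1(T_{\log})\to H^1(\Omega^1_{\log})$. This gives the open embedding, and shows that the Hodge filtration has $F^1=\omega^\perp$. So a lift of $x$ has zero image in the second direct image of $\cO$ over $\cK_x$. The exponential sequence gives the line bundle.
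\end{proof}

The family is also universal at nearby points with $t=0$. Rescaling the trivialisation of $\bigotimes L_i$ rescales $t$, and moves the period $\omega(D)$ through its orbit under $\exp(\CC N)$.

Let $x$ be positive with $(\omega(D),x)=0$. Say that $D$ is \emph{$x$-polarised} if some fibre over $\cK_x\setminus\{t=0\}$ lies in $\frM$ and has $x$ as an ample class. The ample locus is the complement of an analytic subset. So it is then dense and connected in $\cK_x\setminus\{t=0\}$, and all fibres over it lie in $\frM$. The fibre $Y^0_0$ is $x$-polarised for all $x\in\cC$.

\begin{lemma}\label{lem:pol}
Being $x$-polarised is preserved along paths of log fibres with $(\omega,x)=0$. Moreover, suppose $D$ is $x$-polarised and a lift of $x$ is ample on its components. Then $D$ is $h$-polarised for every positive $h$ with $(\omega(D),h)=0$.
\end{lemma}

\begin{proof}
For the first claim, cover the path by overlapping Kuranishi spaces and use the density of the ample locus. For the second, the line bundle of Lemma \ref{lem:kur} is ample on $D$, and so over all of $\cK_x$ after shrinking. Hence every smooth fibre over $\cK_x$ lies in $\frM$. By Lemma \ref{lem:kur}, $\cK_x\cap\cK_h$ has a point with $t\neq0$. A very general nearby point of $\cK_h$ gives a K\"ahler manifold in $\frM$ whose Picard group is spanned rationally by $h$. There $h$ is ample, by (H3).
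\end{proof}

\subsection{Reaching all limit periods}

In the Kuranishi space of $Y^0_0$, let $\cK'$ be the submanifold where $t=0$ and $\omega$ induces a multiple of $\varpi$ on $J$. The period map $\cK'\to\bA$ is a submersion.

\begin{lemma}\label{lem:alg}
There is a dense Zariski open subset $\bT^\circ\subset\bT$, with preimage $\bA^\circ\subset\bA$, having the following property. Every point of $\cK'$ outside a proper analytic subset maps into $\bA^\circ$, and every path in $\bA^\circ$ starting at its image lifts to a path of log fibres. The classes $\tilde x$, for $x\in\cC$, are ample on the components of these log fibres.
\end{lemma}

\begin{proof}
By the Clemens--Schmid sequence, the weight two part of $H^2(Y^0_0)$ has type $(1,1)$. The same holds for all fibres over $\cK'$, as the Hodge numbers are constant. So the classes $\tilde x$ remain algebraic, and ample, on every component. The components, their gluing maps and the logarithmic structures are therefore parametrised by Hilbert schemes, schemes of morphisms and Picard spaces. Hence the family over $\cK'$ is pulled back from an algebraic family over a variety $S$, in which we may assume the image of $\cK'$ is Zariski dense.

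On $S$, the quotient $\ker N$ of $H^2(D)$ is a variation of mixed Hodge structure of geometric origin, and so is admissible. It is an extension of $\overline\Lambda$, of type $(1,1)$, by $J$. In type II, the elliptic curve defined by $J$ has constant $j$-invariant on $\cK'$, hence on $S$. So both graded pieces become constant on a finite cover of $S$ to which $\cK'$ lifts. Replace $S$ by this cover.

Since $F^1=\omega^\perp$, the extension class is the period map $S\to\bT$. Its coordinates are admissible normal functions with values in $\bG$, so it is algebraic on the smooth locus \cite{Sai}. It is dominant because $\cK'\to\bA$ is a submersion. Shrink $S$ so that its fibres are log fibres on whose components the $\tilde x$ are ample. Shrink it further so that it is a topological fibre bundle over a Zariski open set $\bT^\circ$. Paths in $\bT^\circ$ then lift to $S$. The periods of the transported markings follow the given path in $\bA^\circ$, because $\bA\to\bT$ is a covering.
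\end{proof}

Let $\Gamma$ be the group of orientation-preserving isometries of $\Lambda$ which act trivially on $\Lambda_{\mathrm{tr}}$ and on the discriminant group. It fixes $N$, $J$ and $\omega_0$, and preserves $\frM$ by (H2). It acts on $\bT$, and acts as a lattice on the hyperbolic space $\mathbb H$ of $\overline\Lambda$.

\begin{lemma}\label{lem:dense}
Let $x_0\in\mathbb H$, and let $O$ be an open subset of $\mathbb H\cup\partial\mathbb H$ meeting $\partial\mathbb H$. Then $\gamma^{-1}x_0\in O$ for some $\gamma\in\Gamma$. If $\psi\in\bT$ is not torsion, the points $\gamma\psi$ for such $\gamma$ are Zariski dense in $\bT$.
\end{lemma}

\begin{proof}
The limit set of $\Gamma$ is all of $\partial\mathbb H$, which gives the first claim. Translating $O$ and $\psi$ together, we may assume $x_0\in O$. Fix a finite generating set of $\Gamma$. Replace $O$ by the union of $x_0$ and a neighbourhood of a boundary point, so small that $\overline O\cup g^{-1}\overline O$ does not contain $\partial\mathbb H$ for any generator $g$. Consider the semigroup $\Sigma=\{\gamma:\gamma^{-1}O\subset O\}$.

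Given $g$, choose a loxodromic $\gamma\in\Gamma$ whose repelling point lies in $O$ and whose attracting point lies outside $\overline O\cup g^{-1}\overline O$. Then $\gamma^n$ and $g\gamma^n$ lie in $\Sigma$ for large $n$. So $\Sigma$ generates $\Gamma$ as a group. Each element of $\Sigma$ maps the Zariski closure of $\Sigma\psi$ into itself, hence onto itself. This closure is therefore $\Gamma$-invariant.

The orbit of $\psi$ lies in a finitely generated subgroup of $\bT$. By the Mordell--Lang theorem \cite{Lau,Fal94}, the closure is a finite union of cosets of connected subgroups. Each of these subgroups is invariant under a subgroup of finite index in $\Gamma$, which acts irreducibly on $\overline\Lambda_\CC$ by Borel density. So the closure is $\bT$ or is finite. In the second case a subgroup of finite index fixes $\psi$. The vectors $\gamma a-a$, for $\gamma$ in this subgroup, span a sublattice of finite index in $\overline\Lambda$ killed by $\psi$. Then $\psi$ is torsion.
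\end{proof}

\subsection{The good degeneration}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\psi\in\bT$ be the image of $\omega_Z(0)$. If $\psi$ is torsion, take $\omega_0=\omega_Z(0)$. Otherwise take any $\omega_0$ as above. After a base change, $Z$ and the degeneration $Y^0$ of Proposition \ref{prop:ref} have the same monodromy. Let $h$ be the polarisation of $Z$, and $\NS$ the N\'eron--Severi lattice of its very general fibre. Fix $x_0\in\cC$.

\emph{Step 1: choice of marking.} Suppose the Picard number is not maximal. Then $h$ is the orthogonal projection to $\NS_\RR$ of an isotropic vector of $\overline\Lambda_\RR$. Let $O$ be a neighbourhood of this point of $\partial\mathbb H$, consisting of classes whose projection is ample on the very general $Z_t$. If the Picard number is maximal, let $O=\mathbb H\cup\partial\mathbb H$. By Lemma \ref{lem:dense}, we can change the marking of $Z$ by an element of $\Gamma$ so that $x_0\in O$, and so that $\psi\in\bT^\circ$ if $\psi$ is not torsion.

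\emph{Step 2: choice of special fibre.} We find an $h$-polarised log fibre $D$ with $\omega(D)=\omega_Z(0)$, and a class $x\in\cC\cap O$ with $\tilde x$ ample on the components of $D$. If $\psi$ is torsion, $D=Y^0_0$ and $x=x_0$ work, by Lemma \ref{lem:pol}.

Otherwise, write $\bA_x\subset\bA$ for the hyperplane of forms vanishing on $x$. The image of $\bA_h$ in $\bT$ is an irreducible algebraic coset which meets $\bT^\circ$. So only finitely many of its divisors miss $\bT^\circ$. For $x$ independent of $h$ in $\overline\Lambda_\QQ$, the image of $\bA_x\cap\bA_h$ is a divisor in this coset, and determines the plane spanned by $x$ and $h$. Hence $\bA_x\cap\bA_h$ meets $\bA^\circ$ for all $x$ outside finitely many planes. Likewise, the exceptional set of Lemma \ref{lem:alg} contains only finitely many of the germs $\cK'\cap\cK_x$. Choose $x\in\cC\cap O$ avoiding both exceptions.

Start at a general point of $\cK'\cap\cK_x$, which is $x$-polarised. Follow a path in $\bA_x\cap\bA^\circ$ to a point of $\bA_h$, and then a path in $\bA_h\cap\bA^\circ$ to the class of $\omega_Z(0)$. Both sets are connected, being complements of proper analytic subsets in affine spaces. Lift the path by Lemma \ref{lem:alg}. By Lemma \ref{lem:pol}, the log fibres are $x$-polarised along the first part and $h$-polarised along the second. Rescaling the logarithmic structure at the endpoint gives $D$.

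Let $\cK$ be the Kuranishi space of $D$. By Lemma \ref{lem:kur}, $t\mapsto(\omega_Z(t),t)$ defines an arc in $\cK_h$. Let $Y\to\Delta$ be the induced family. It satisfies conditions (1) and (2) of Definition \ref{def:good}, and its special fibre has projective components.

\emph{Step 3: $Y$ is bimeromorphic to $Z$.} The line bundle given by $h$ is ample over a dense open subset of $\cK_h$. By semicontinuity it is big on every smooth fibre. So $Y\to\Delta$ is Moishezon.

Fix $t\neq0$, and take a small disc in $\cK_h$ through the point of $Y_t$, whose general point lies in the ample locus. Over this disc we have a smooth Moishezon deformation of $Y_t$. By the local Torelli theorem we also have a projective deformation of $Z_t$ with the same periods. Their general fibres lie in $\frM$, so are bimeromorphic by (H1). By Lemma \ref{lem:moish}, the two total spaces are bimeromorphic after base change. They are smooth with trivial canonical bundle, so the map is an isomorphism in codimension one. Hence $Y_t$ is bimeromorphic to $Z_t$. A second application of Lemma \ref{lem:moish} shows that $Y$ and $Z$ are bimeromorphic after base change.

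\emph{Step 4: the smooth fibres.} We follow an argument of Koll\'ar. Since $\tilde x$ is ample on each component of $Y_0$, there is $\epsilon>0$ with
\[
\tilde x\cdot G\geq\epsilon\operatorname{mult}_pG
\]
for all pointed curves $(G,p)$ in $Y_0$. As $Y\to\Delta$ is Moishezon, pointed curves in a very general fibre specialise to $Y_0$, so the same inequality holds there \cite[proof of Proposition 16]{Kol}.

Let $x'$ be the projection of $x$ to $\NS_\QQ$. On a very general $Y_t$, the class $x-x'$ is transcendental, so has degree zero on curves. Thus $x'$ is ample, by Seshadri's criterion for algebraic spaces \cite[Theorem 8]{Kol}. A multiple of $x'$ extends to a line bundle on $Y$, by Lemma \ref{lem:kur}. So it is ample on $Y_t$ for all small $t\neq0$. These fibres are therefore projective hyperk\"ahler manifolds. They lie in $\frM$, since nearby fibres over $\cK_h$ do.

If the Picard number is not maximal, $x'$ is also ample on the very general $Z_t$, because $x\in O$. Then $Y_t\cong Z_t$ by (H1), and Lemma \ref{lem:moish} gives an isomorphism over $\Delta^*$ after base change. Finally, Remark \ref{rem:kkms} restores semistability after the base changes made in Steps 3 and 4.
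\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
In type I, after base change, $Z$ is bimeromorphic to a smooth proper family with projective hyperk\"ahler fibres \cite[Theorem 0.7]{KLSV}. In types II and III, combine Lemma \ref{lem:sqfree} with Theorem \ref{thm:B}.
\end{proof}

\end{document}
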